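\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\LCM}{\operatorname{lcm}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Cilleruelo's conjecture at almost all scales]{On the least common multiple of polynomial values: Cilleruelo's conjecture at almost all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

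\begin{abstract}
Let $f\in\Z[x]$ be irreducible of degree $d\geq2$ and let $L_f(n)$ be the least common multiple of $f(1),\ldots,f(n)$. Cilleruelo conjectured that $\log L_f(n)\sim(d-1)n\log n$. This is open for every polynomial of degree at least three. We prove that, for every $f$, the formula holds as $n\to\infty$ along a set of logarithmic density one. In particular, the upper limit of $\log L_f(n)/(n\log n)$ equals $d-1$, and the logarithmically averaged form of the conjecture is true. The proof uses an auxiliary polynomial that vanishes on many lattice boxes at once, together with an arithmetic zero estimate for integer-valued polynomials. As an application we obtain a law of large numbers, uniform in $k$ along the same set, for the least common multiple of the values of $f$ at $k$ random integers from $\{1,\ldots,n\}$.
\end{abstract}

\maketitle

\section{Introduction}

It has been known since Chebyshev that the prime number theorem can be phrased as $\log\LCM(1,2,\ldots,n)\sim n$. It is natural to ask what happens when the integers are replaced by the values of a polynomial $f\in\Z[x]$, that is, how fast
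\[
L_f(n)=\LCM\bigl(f(1),f(2),\ldots,f(n)\bigr)
\]
grows. For linear $f$ the logarithm still grows linearly, see \cite{BKS}. For $f$ irreducible of degree $d\geq2$, Cilleruelo \cite{Cil} conjectured that
\begin{equation}\label{eq:conj}
\log L_f(n)\sim(d-1)\,n\log n,\qquad n\to\infty,
\end{equation}
and he proved this for $d=2$.

The reasoning behind \eqref{eq:conj} is short. The logarithm of $|f(1)\cdots f(n)|$ is about $dn\log n$. The primes up to $n$ account for $n\log n$ of this, and they contribute very little to the least common multiple. So \eqref{eq:conj} says that a prime larger than $n$ rarely divides two of the values. For $d=2$ this follows by factoring $f(m)-f(m')$ into linear forms. For $d\geq3$ one has to show that few primes have two unusually small roots of $f$, and little is known about roots of such congruences to prime moduli.

Cilleruelo's argument gives the upper bound in \eqref{eq:conj} for all $d$. Lower bounds of the form $\log L_f(n)\geq(c+o(1))n\log n$ were obtained by Maynard and Rudnick \cite{MR} with $c=1/d$ and by Sah \cite{Sah} with $c=1$. Technau \cite{Tec} reached $c=2(d-1)/d$ for even polynomials, and Entin \cite{Ent} treated a wider class that includes all compositions. These proofs bound the number of values that a single large prime can divide. All the resulting constants are smaller than $2$, whatever the degree. Rudnick and Zehavi \cite{RZ} proved a version of \eqref{eq:conj} for most shifts $f-c$, with $n$ tied to the range of $c$. Analogues over function fields and number fields are studied in \cite{EL,Vig}. To our knowledge, there was no polynomial of degree $d\geq3$ for which \eqref{eq:conj} had been established even along a subsequence.

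Our starting point was the probabilistic side of the subject. Bostan, Marynych and Raschel \cite{BMR} described the limit law of the least common multiple of a fixed number $k$ of independent uniform elements of $\{1,\ldots,n\}$. They measure the gap between the product and the least common multiple by trimmed sums of exponents of primes. Growing $k$ is considered in \cite{BIM}, polynomial expressions in a fixed number of random integers in \cite{KM}, and random subsets in \cite{AKM,CRSZ}. In \cite{CRSZ} the random model is compared with polynomial sequences. If $f$ is applied to each of the $k$ random integers and $k$ grows, then one arrives at \eqref{eq:conj}.

In this paper we prove \eqref{eq:conj} for every irreducible $f$ and all $n$ outside a set of logarithmic density zero, see Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. We do not prove that the exceptional set can be removed. The corresponding result for $k$ random integers is Theorem~\ref{thm:random}.

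The idea is to treat many scales together. Suppose for simplicity that $f$ is monic. A large prime dividing both $f(m)$ and $f(m')$ makes a pair $\xi=(\alpha,\beta)$ of roots of $f$ congruent to the lattice point $(m,m')$ modulo a prime ideal. If $G\in\Z[x,y]$ vanishes to order $w$ at all lattice points of a box of side $N$, then the $w$th power of each prime ideal arising from that box divides $G(\xi)$. This costs about $(wN)^2$ linear conditions on $G$. If \eqref{eq:conj} fails at scale $N$, it produces a divisor of $G(\xi)$ of logarithmic size about $wN\log N$. Now take $J$ such scales, with $wN=M$ for each of them. A polynomial of degree about $M\sqrt J$ meets all the conditions, while the divisor has logarithmic size about $MJ\log N$. For large $J$ this forces $G(\xi)=0$, and the same happens at many integer translates of $\xi$. The degree of $G$ is large enough to allow all these zeros. We rule them out by means of its height, see Proposition~\ref{prop:zero}.

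Several ingredients have a history. Bounds for greatest common divisors from sections vanishing to high order in codimension at least two appear in the work of Barrios \cite{Bar} and Matsuzawa \cite{Mat}. The use of binomial coefficients to keep an auxiliary polynomial small goes back to Fel'dman \cite{Fel}. Multiple zeros of resultants play a central part in Roy's small value estimates \cite{Roy}. Finally, summing squares over many scales is the mechanism of Erd\H{o}s's theorem on infinite Sidon sets, see Chap.~II in \cite{HR}.

Throughout, $f\in\Z[x]$ is irreducible over $\Q$ and has degree $d\geq2$. The letter $p$ stands for a prime, and $\lambda_p(m)$ is the exponent of $p$ in a nonzero rational number $m$. The norm of a prime ideal $\fp$ is $\Nm\fp$. A polynomial with rational coefficients is \emph{integer-valued} if it takes integer values at all integer points. A set $\mathcal N\subset\N$ has \emph{logarithmic density one} if $\sum_{n\leq X,\,n\in\mathcal N}1/n\sim\log X$. Implied constants may depend on $f$, or on the fixed data $K,\alpha,\beta$ introduced below.

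\section{Main results}\label{sec:results}

For $n\geq2$ put
\[
\Delta_f(n)=d-1-\frac{\log L_f(n)}{n\log n},
\]
so that \eqref{eq:conj} reads $\Delta_f(n)\to0$. This error is governed by the trimmed sum
\begin{equation}\label{eq:T}
T_f(n)=\sum_{p>n}\Bigl(\sum_{m=1}^n\lambda_p(f(m))-\max_{1\leq m\leq n}\lambda_p(f(m))\Bigr)\log p\geq0 .
\end{equation}
The next statement is essentially contained in \cite{Cil,MR,Sah}.

\begin{proposition}\label{prop:trim}
For $n\geq2$ we have
\[
\log L_f(n)=(d-1)n\log n-T_f(n)+O(n).
\]
\end{proposition}

All proofs are given in Section~\ref{sec:proofs}. Here is the main result.

\begin{theorem}\label{thm:main}
There is a constant $C_f$ such that, for every $X\geq3$,
\begin{equation}\label{eq:main}
\sum_{X\leq n\leq X\log X}\frac{\Delta_f(n)^2}{n}\leq C_f .
\end{equation}
\end{theorem}

The weights $1/n$ in \eqref{eq:main} add up to about $\log\log X$. Hence $\Delta_f$ is small on most of the range, wherever that range is placed.

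\begin{corollary}\label{cor:main}
The following assertions hold.
\begin{enumerate}[label=(\roman*)]
\item The set $\mathcal N_f=\{n\geq3:|\Delta_f(n)|\leq(\log\log n)^{-1/3}\}$ has logarithmic density one. Along this set,
\[
\log L_f(n)\sim(d-1)\,n\log n .
\]
\item For every $\varepsilon>0$ there is $C=C(f,\varepsilon)$ such that, for all large $X$, the interval $[X,CX]$ contains an integer $n$ with $|\Delta_f(n)|\leq\varepsilon$. Moreover,
\[
\limsup_{n\to\infty}\frac{\log L_f(n)}{n\log n}=d-1 .
\]
\item With $L_f(0)=1$, we have, as $X\to\infty$ without restriction,
\[
\sum_{n\leq X}\frac1n\log\frac{L_f(n)}{L_f(n-1)}\sim\frac{d-1}{2}(\log X)^2 .
\]
\end{enumerate}
\end{corollary}

\begin{remark}
By part (ii), conjecture \eqref{eq:conj} is equivalent to the existence of the limit of $\log L_f(n)/(n\log n)$. Theorem~\ref{thm:main} does not exclude a sparse sequence of bad scales. Since $L_f$ is nondecreasing, the asymptotic formula in (i) along a set of natural density one would already be the full conjecture.
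\end{remark}

\begin{remark}
Sah \cite{Sah} conjectured that \eqref{eq:conj} also holds for the radical of $L_f(n)$, that is, the product of its distinct prime factors. The logarithms of $L_f(n)$ and of its radical differ by $O(n+s(n)\log n)$, where $s(n)$ counts the $m\leq n$ such that $p^2\mid f(m)$ for some $p>n$. Hooley \cite{Hoo} proved that $s(n)=o(n)$ when $d=3$. Hence Sah's conjecture holds along $\mathcal N_f$ for every irreducible cubic.
\end{remark}

Theorem~\ref{thm:main} comes from a result about two algebraic numbers, which need not be conjugate. Let $K\subset\C$ be a number field with ring of integers $\mathcal O_K$. Call a pair $(\alpha,\beta)\in\mathcal O_K^2$ \emph{independent} if $1,\alpha,\beta$ are linearly independent over $\Q$. For such a pair, let $\mathcal S(N)$ be the set of prime ideals of $\mathcal O_K$ that divide both $\prod_{|m|\leq N}(\alpha-m)$ and $\prod_{|m|\leq N}(\beta-m)$, and put
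\[
W_{\alpha,\beta}(N)=\sum_{\fp\in\mathcal S(N)}\log\Nm\fp .
\]
Trivially $W_{\alpha,\beta}(N)\ll N\log N$ for $N\geq2$. This order of magnitude can be attained only rarely.

\begin{theorem}\label{thm:gcd}
Let $(\alpha,\beta)$ be independent. Then, for all integers $R\geq3$,
\[
\sum_{j\geq0,\ 2^j\leq\log R}\left(\frac{W_{\alpha,\beta}(2^jR)}{2^jR\log R}\right)^2\ll1 .
\]
\end{theorem}

The central step in its proof is the following zero estimate. When $D$ is comparable to $R$, it says that an integer-valued polynomial of degree $D$ vanishing on the shifted grid has size at least $\exp(cD\log D)$.

\begin{proposition}\label{prop:zero}
Let $(\alpha,\beta)$ be independent and let $2\leq R\leq D$ be integers. Let $F\in\Q[x,y]$ be a nonzero integer-valued polynomial of degree at most $D$ in each variable, and suppose that $F(\alpha+i,\beta+j)=0$ for all integers $0\leq i,j<2R$. Then
\[
R^2\log R\ll D\,(D+\log\|F\|),
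\]
where $\|F\|=\max\{|F(x,y)|:x,y\in\C,\ |x|,|y|\leq3D\}$.
\end{proposition}

We end this section with the random model. Let $X_1^{(n)},\ldots,X_k^{(n)}$ be independent and uniformly distributed on $\{1,\ldots,n\}$, and put
\[
L_{f,n}(k)=\LCM\bigl(f(X_1^{(n)}),\ldots,f(X_k^{(n)})\bigr),\qquad
\kappa=n\Bigl(1-\Bigl(1-\frac1n\Bigr)^k\Bigr).
\]
Thus $\kappa$ is the expected number of distinct elements in the sample.

\begin{theorem}\label{thm:random}
Uniformly in $n\geq2$ and $k\geq1$,
\[
\E\left|\frac{\log L_{f,n}(k)}{\kappa\,(d\log n-\log\kappa)}-1\right|\ll\frac1{\sqrt{\log n}}+\frac\kappa n\,|\Delta_f(n)| .
\]
In particular, the left-hand side tends to zero uniformly in $k$ as $n\to\infty$ in $\mathcal N_f$. If $k=o(n)$, it tends to zero along all integers $n$.
\end{theorem}

\section{Proofs}\label{sec:proofs}

We use Chebyshev's bound $\pi(y)\ll y/\log y$ freely. We also need Landau's estimate \cite{Lan}: for the prime ideals of a fixed number field,
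\begin{equation}\label{eq:landau}
\sum_{\Nm\fp\leq y}\frac{\log\Nm\fp}{\Nm\fp}=\log y+O(1),\qquad y\geq1 .
\end{equation}
For the number $\varrho(q)$ of roots of $f$ modulo $q$, one has, see \cite{Nag},
\begin{equation}\label{eq:nagell}
\varrho(p^j)\ll1,\qquad\sum_{p\leq y}\frac{\varrho(p)\log p}{p}=\log y+O(1).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:trim}]
Let $c_n(p^j)$ be the number of $m\leq n$ with $p^j\mid f(m)$. Then
\begin{equation}\label{eq:count}
c_n(p^j)=\frac{n\varrho(p^j)}{p^j}+O(1),\quad\text{and}\quad c_n(p^j)=0\ \text{ unless }\ j\ll\frac{\log n}{\log p}.
\end{equation}
Let $1\leq y\leq n$. By \eqref{eq:nagell} and \eqref{eq:count},
\[
\sum_{p\leq y}\log p\sum_{j\geq1}c_n(p^j)=n\log y+O\bigl(n+\pi(n)\log n\bigr)=n\log y+O(n).
\]
Subtracting this from $\sum_{m\leq n}\log|f(m)|=dn\log n+O(n)$, we get
\begin{equation}\label{eq:roughmean}
\sum_{m\leq n}\sum_{p>y}\lambda_p(f(m))\log p=n(d\log n-\log y)+O(n).
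\end{equation}
The primes $p\leq n$ contribute $O(\pi(n)\log n)=O(n)$ to $\log L_f(n)$. It remains to take $y=n$ in \eqref{eq:roughmean} and to use \eqref{eq:T}.
\end{proof}

The zero estimate requires two lemmas. The first one collects standard properties of integer-valued polynomials. We write $\Lambda=\LCM(1,\ldots,D)$, so that $\log\Lambda\ll D$.

\begin{lemma}\label{lem:binom}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For $z\in\C$ and integers $\ell\geq0$, we have $|\binom z\ell|\leq2^{|z|+\ell}$.
\item If $Q\in\Q[x]$ is integer-valued of degree at most $D$, then $D!\,Q\in\Z[x]$, and $Q(m+\Lambda z)\in\Z[z]$ for every $m\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\ell\geq1$ and $s=\lceil|z|\rceil$ we have $|\binom z\ell|\leq\binom{s+\ell-1}{\ell}\leq2^{s+\ell-1}$, which gives (i). The polynomial $Q(m+x)$ is integer-valued, so it is an integer linear combination of the $\binom x\ell$ with $0\leq\ell\leq D$. Part (ii) follows because, for $1\leq\ell\leq D$,
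\[
D!\binom x\ell\in\Z[x],\qquad
\binom{\Lambda z}{\ell}=\frac{\Lambda z}{\ell}\prod_{i=1}^{\ell-1}\Bigl(\frac{\Lambda z}{i}-1\Bigr)\in\Z[z].\qedhere
\]
\end{proof}

The second lemma is a zero estimate in one variable for determinants.

\begin{lemma}\label{lem:det}
Fix $c>0$ and let $2\leq R\leq D$ be integers. Let $\theta\in K\setminus\Q$, and assume that its primitive minimal polynomial $P\in\Z[x]$ has coefficients of modulus at most $D^c$. Consider an $r\times r$ matrix whose entries are integer-valued polynomials in $x$ of degree at most $D$, bounded in modulus by $B\geq1$ on the disc $|x|\leq D$. Suppose that its determinant $\rho(x)$ is not identically zero and vanishes to order at least $\mu$ at each of $\theta,\theta+1,\ldots,\theta+R-1$. Then
\[
\mu R\log R\ll\mu D+r\bigl(D+\log(rB)\bigr),
\]
where the implied constant depends only on $K$ and $c$.
\end{lemma}

\begin{proof}
Since $\deg\rho\leq rD$, there is $m\in\{0,\ldots,D-1\}$ at which the order of vanishing $t$ of $\rho$ is at most $r$. Let $b\neq0$ be the coefficient of $z^t$ in $\rho(m+z)$. Lemma~\ref{lem:binom}(ii), applied to the entries, shows that $\rho(m+\Lambda z)\in\Z[z]$. Hence $\Lambda^tb$ is a nonzero integer. Cauchy's inequality on the circle $|z|=1$ gives $|b|\leq r!\,B^r$, so
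\begin{equation}\label{eq:bupper}
\log|\Lambda^tb|\ll r\bigl(D+\log(rB)\bigr).
\end{equation}

The polynomials $P(x-i)$, $0\leq i<R$, are primitive, irreducible of degree at least two, and pairwise non-proportional. Therefore
\[
\rho(x)=(x-m)^t\,\sigma(x)\prod_{i=0}^{R-1}P(x-i)^\mu
\]
with $\sigma\in\Q[x]$. Thus $b=\sigma(m)\Pi^\mu$, where $\Pi=\prod_{i=0}^{R-1}P(m-i)$.

Let $p>D$. The entries of the matrix have $p$-integral coefficients by Lemma~\ref{lem:binom}(ii). The same is then true of $\rho$ and, by Gauss's lemma, of $\sigma$. So $\lambda_p(\Lambda^tb)\geq\mu\lambda_p(\Pi)$, and Lemma~\ref{lem:rough} in the Appendix gives
\[
\log|\Lambda^tb|\geq\mu\sum_{p>D}\lambda_p(\Pi)\log p\geq\mu\Bigl(\frac12R\log R-O(D)\Bigr).
\]
Together with \eqref{eq:bupper} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
The polynomial $F$ has a nonzero integer value on $\{0,\ldots,D\}^2$, so $\|F\|\geq1$. If $R^2\leq2D$, then $R^2\log R\leq2D^2$ and we are done. Assume that $R^2>2D$.

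Write $\xi=(\alpha,\beta)$ and $\Gamma=\{0,\ldots,R-1\}^2$. For $g=(g_1,g_2)\in\Gamma$ put $F_g(x,y)=F(x+g_1,y+g_2)$. By hypothesis,
\begin{equation}\label{eq:vanish}
F_g(\xi+h)=0,\qquad g,h\in\Gamma .
\end{equation}
Let $\Phi$ be a greatest common divisor in $\Q[x,y]$ of all the $F_g$, and write $F_g=\Phi H_g$. There are two cases.

\smallskip
\emph{Case 1: $\Phi(\xi+h)=0$ for some $h\in\Gamma$.}
Let $\Psi\in\Q[x,y]$ be an irreducible factor of $\Phi$ with $\Psi(\xi+h)=0$. Writing $z=(x,y)$, we see that $\Psi(z-g)$ divides $F(z)$ for every $g\in\Gamma$. The total degree of $F$ is at most $2D<R^2$, so two of these $R^2$ irreducible polynomials are proportional. They have the same homogeneous part of top degree, so they are equal. Thus $\Psi(z+u)=\Psi(z)$ for some nonzero $u\in\Z^2$ with $|u_1|,|u_2|<R$. It follows that $\Psi(z+tu)=\Psi(z)$ for all $t\in\Z$, and hence for all $t\in\C$. Consequently
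\begin{equation}\label{eq:lines}
F(\xi+h+g+tu)=0,\qquad g\in\Gamma,\ t\in\C .
\end{equation}

Exchanging the two coordinates if necessary, we may assume that $u_2\neq0$. Choose $y_0\in\{0,\ldots,D\}$ such that $F(x,y_0)$ is not identically zero, and put
\[
\theta=\alpha+h_1+\frac{u_1}{u_2}(y_0-\beta-h_2).
\]
Taking $g=(i,0)$ and $t=(y_0-\beta-h_2)/u_2$ in \eqref{eq:lines}, we get $F(\theta+i,y_0)=0$ for $0\leq i<R$. The number $\theta\in K$ is irrational because $(\alpha,\beta)$ is independent. Moreover, $u_2\theta$ is an algebraic integer whose conjugates are all $O(D^2)$. So the primitive minimal polynomial of $\theta$ has coefficients of modulus at most $D^c$, where $c$ depends only on $K,\alpha,\beta$.

Apply Lemma~\ref{lem:det} to the $1\times1$ matrix $F(x,y_0)$, with $\mu=1$ and $B=\|F\|$. It gives $R\log R\ll D+\log\|F\|$, and the claim follows since $R\leq D$.

\smallskip
\emph{Case 2: $\Phi(\xi+h)\neq0$ for all $h\in\Gamma$.}
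Define a matrix $A(x)$, with rows indexed by $(g,i)\in\Gamma\times\{0,\ldots,D\}$ and columns by $\ell\in\{0,\ldots,2D\}$, through
\begin{equation}\label{eq:rows}
\binom yiF_g(x,y)=\sum_{\ell=0}^{2D}A_{(g,i),\ell}(x)\binom y\ell .
\end{equation}
Newton's interpolation formula gives
\[
A_{(g,i),\ell}(x)=\sum_{s=0}^{\ell}(-1)^{\ell-s}\binom\ell s\binom siF(x+g_1,s+g_2).
\]
Hence the entries are integer-valued of degree at most $D$, and they are bounded by $B=16^D\|F\|$ on the disc $|x|\leq D$.

All the $H_g$ have the same degree $e\leq D$ in $y$. We claim that the rank of $A(x)$ over $\Q(x)$ is
\[
r=D+e+1 .
\]
It suffices to show that the polynomials $y^iH_g$, with $0\leq i\leq D$ and $g\in\Gamma$, span the space of all polynomials in $\Q(x)[y]$ of degree less than $r$. This is clear if $e=0$. Otherwise, note that the $H_g$ have no common factor in $\Q(x)[y]$, by Gauss's lemma. As the field $\Q(x)$ is infinite, some linear combination $H$ of them is coprime to $H_{(0,0)}$. The linear map
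\[
(U,V)\mapsto UH_{(0,0)}+VH,\qquad\deg_yU\leq D,\quad\deg_yV<e,
\]
is then injective. Its domain has dimension $r$, and its image lies in the span in question. This proves the claim.

Now fix $h_1\in\{0,\ldots,R-1\}$ and set $x=\alpha+h_1$. The left-hand side of \eqref{eq:rows} becomes the product of the fixed polynomial $\Phi(\alpha+h_1,y)$ and of $\binom yiH_g(\alpha+h_1,y)$. The second factor has degree less than $r$. By \eqref{eq:vanish} and the assumption of Case~2, it vanishes at the $R$ points $y=\beta,\ldots,\beta+R-1$. Since $R\leq r$, such polynomials form a space of dimension $r-R$. Therefore $A(\alpha+h_1)$ has rank at most $r-R$.

Choose an $r\times r$ submatrix of $A(x)$ whose determinant is not identically zero. It has corank at least $R$ at each of the points $\alpha,\ldots,\alpha+R-1$, so its determinant vanishes there to order at least $R$. Lemma~\ref{lem:det}, with $\theta=\alpha$, $\mu=R$ and $r\leq2D+1$, yields
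\[
R^2\log R\ll RD+D\bigl(D+\log(rB)\bigr)\ll D\,(D+\log\|F\|).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gcd}]
Write $W=W_{\alpha,\beta}$ and $\xi=(\alpha,\beta)$. In view of the trivial bound for $W$, we may assume that $R$ is large. Let $J\geq0$ be an integer with
\begin{equation}\label{eq:J}
2^J\leq(\log R)^{1/4},
\end{equation}
and put $N_j=2^jR$ and $M=N_J$. We shall prove that
\begin{equation}\label{eq:block}
\sum_{j=0}^J\Bigl(\frac{W(N_j)}{N_j}\Bigr)^2\ll(\log R)^2 .
\end{equation}
This implies the theorem. Indeed, take the largest $J$ allowed by \eqref{eq:J}. Then $2^{4(J+1)}>\log R$, and it is enough to apply \eqref{eq:block} with $R$ replaced by $2^{i(J+1)}R$ for $i=0,1,2,3$.

Put $\mathcal S_0=\mathcal S(N_0)$ and $\mathcal S_j=\mathcal S(N_j)\setminus\mathcal S(N_{j-1})$ for $1\leq j\leq J$. These sets are disjoint. Let $V_j=\sum_{\fp\in\mathcal S_j}\log\Nm\fp$. Fix real numbers $b_0,\ldots,b_J\geq0$ with $\sum_jb_j^2=1$, and set
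\[
w_j=\lceil b_jM/N_j\rceil\leq2^J,\qquad\mathcal B_j=\Z^2\cap[-N_j,3N_j)^2,\qquad D=13M .
\]

\smallskip
\emph{Step 1: the auxiliary polynomial.}
We look for a nonzero polynomial
\[
F(x,y)=\sum_{\ell_1,\ell_2=0}^Dc_{\ell_1,\ell_2}\binom x{\ell_1}\binom y{\ell_2},\qquad c_{\ell_1,\ell_2}\in\Z,
\]
that vanishes to order at least $w_j$ at each point of $\mathcal B_j$, for every $j$. This means that the coefficient of $z_1^{i_1}z_2^{i_2}$ in $F(s_1+\Lambda z_1,s_2+\Lambda z_2)$ is zero whenever $s\in\mathcal B_j$ and $i_1+i_2<w_j$. The number of these linear equations is at most
\[
\sum_{j=0}^J16N_j^2w_j^2\leq16\sum_{j=0}^J(b_jM+N_j)^2\leq32\Bigl(M^2+\frac43M^2\Bigr)<75M^2 .
\]
This is less than half of the number $(D+1)^2$ of unknowns.

By Lemma~\ref{lem:binom}(ii) the equations have integer coefficients. By Lemma~\ref{lem:binom}(i) we have $|\binom{m+z}{\ell}|\leq4^D$ for $|m|\leq3M$, $|z|=1$ and $\ell\leq D$. So, by Cauchy's inequality, the coefficients have modulus at most $\Lambda^{2^J}16^D$.

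Siegel's lemma, see Lemma~2.9.1 in \cite{BG}, states that $u$ homogeneous linear equations in $v>u$ unknowns, with integer coefficients of modulus at most $B\geq1$, have a nonzero integer solution bounded by $(vB)^{u/(v-u)}$. In our situation the exponent is at most one. We obtain a nonzero $F$ with $|c_{\ell_1,\ell_2}|\leq(D+1)^2\Lambda^{2^J}16^D$. Another application of Lemma~\ref{lem:binom}(i) gives
\begin{equation}\label{eq:height}
\log\|F\|\ll2^JD .
\end{equation}

\smallskip
\emph{Step 2: a nonzero value.}
If $F$ vanished on all of $\xi+\{0,\ldots,2R-1\}^2$, then Proposition~\ref{prop:zero}, together with \eqref{eq:height} and \eqref{eq:J}, would give
\[
R^2\log R\ll2^JD^2\ll8^JR^2\leq R^2(\log R)^{3/4}.
\]
The implied constants do not depend on $J$ or on the $b_j$, so this is false for large $R$. Hence there is $g\in\{0,\ldots,2R-1\}^2$ with $F(\xi+g)\neq0$.

The polynomial $G=(D!)^2F$ has integer coefficients, so $\eta=G(\xi+g)$ is a nonzero element of $\mathcal O_K$. For large $R$, all conjugates of $\alpha+g_1$ and $\beta+g_2$ have modulus at most $3D$. Therefore
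\begin{equation}\label{eq:upper}
\log|\Nm_{K/\Q}(\eta)|\leq[K:\Q]\,(2D\log D+\log\|F\|)\ll M\log R .
\end{equation}

\smallskip
\emph{Step 3: divisibility.}
Let $\fp\in\mathcal S_j$. There is $s\in\Z^2\cap[-N_j,N_j]^2$ such that both coordinates of $\xi-s$ lie in $\fp$. The point $s+g$ belongs to $\mathcal B_j$. Thus $G(s+g+z)$ is a polynomial in $z=(z_1,z_2)$ with integer coefficients and no terms of degree less than $w_j$. Substituting $z=\xi-s$, we find that $\eta\in\fp^{w_j}$. Since the sets $\mathcal S_j$ are disjoint,
\[
\log|\Nm_{K/\Q}(\eta)|\geq\sum_{j=0}^Jw_jV_j\geq M\sum_{j=0}^Jb_j\frac{V_j}{N_j}.
\]
Comparison with \eqref{eq:upper} gives $\sum_jb_jV_j/N_j\ll\log R$. The nonnegative unit vector $(b_j)$ was arbitrary, so
\[
\sum_{j=0}^J\Bigl(\frac{V_j}{N_j}\Bigr)^2\ll(\log R)^2 .
\]
Finally, $W(N_j)/N_j=\sum_{i=0}^j2^{-(j-i)}V_i/N_i$, and convolution with the sequence $(2^{-i})_{i\geq0}$ at most doubles the $\ell^2$ norm. This proves \eqref{eq:block}.
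\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a$ be the leading coefficient of $f$ and $K$ its splitting field. Let $\alpha_1,\ldots,\alpha_d\in\mathcal O_K$ be the roots of $f$ multiplied by $a$. They are distinct, irrational and conjugate, and
\[
a^{d-1}f(x)=\prod_{i=1}^d(ax-\alpha_i).
\]
Let $I$ be the set of $(i,j)$ for which $(\alpha_i,\alpha_j)$ is independent. We first show that, for $n>|a|$,
\begin{equation}\label{eq:TW}
T_f(n)\ll n+\sum_{(i,j)\in I}W_{\alpha_i,\alpha_j}(|a|n).
\end{equation}

A prime $p>n$ divides at most $\varrho(p)\ll1$ of the values $f(1),\ldots,f(n)$, each to a bounded power. So its term in \eqref{eq:T} is $O(\log p)$. The term is zero unless $p$ divides $f(m)$ and $f(m')$ for some $1\leq m<m'\leq n$. In that case choose a prime ideal $\fp$ above $p$. Then
\[
am\equiv\alpha_i,\qquad am'\equiv\alpha_j\pmod\fp
\]
for some $i$ and $j$, and $i\neq j$ because $p\nmid a(m'-m)$. If $(i,j)\in I$, then $\fp$ is counted in $W_{\alpha_i,\alpha_j}(|a|n)$ with weight $\log\Nm\fp\geq\log p$.

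If $(i,j)\notin I$, we use the linear relation between the roots, as in \cite{Ent,Tec}. We have $\alpha_j=u\alpha_i+v$ with $u,v\in\Q$ and $u\neq0$. By Galois conjugation the map $z\mapsto uz+v$ permutes $\alpha_1,\ldots,\alpha_d$, so it has finite order. It is not the identity, hence $u=-1$ and $v=\alpha_i+\alpha_j\in\Z$. Thus $p$ divides $a(m+m')-v$. If this integer is nonzero, then $p\ll n$. If it is zero, then $m\leq|v|$ and $p\leq|f(m)|\ll1$. Such primes contribute $O(n)$ in total, and \eqref{eq:TW} follows.

We may assume that $X$ is large. Put $R=\lceil2|a|X\rceil$. Each $n\in[X,X\log X]$ lies in an interval $[2^\ell X,2^{\ell+1}X)$ with $\ell\geq0$ and $2^\ell\leq\log R$. For $n$ in this interval, Proposition~\ref{prop:trim}, \eqref{eq:TW} and the monotonicity of $W$ give
\[
|\Delta_f(n)|\ll\frac1{\log X}+\sum_{(i,j)\in I}\frac{W_{\alpha_i,\alpha_j}(2^\ell R)}{2^\ell R\log R}.
\]
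The sum of $1/n$ over the interval is $O(1)$, and there are $O(\log\log X)$ values of $\ell$. Squaring, summing over $\ell$ and applying Theorem~\ref{thm:gcd}, we obtain \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $X$ be large and put $Y=\exp\sqrt{\log X}$. The interval $[Y,X]$ is covered by $O(\log X/\log\log X)$ intervals of the form $[Z,Z\log Z]$. Since $\Delta_f$ is bounded, Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:global}
\sum_{2\leq n\leq X}\frac{\Delta_f(n)^2}{n}\ll\log Y+\frac{\log X}{\log\log X}\ll\frac{\log X}{\log\log X}.
\end{equation}
Hence the sum of $1/n$ over $n\leq X$ outside $\mathcal N_f$ is $O(\log X/(\log\log X)^{1/3})$. This proves (i).

For (ii), take $C=\exp(C_f\varepsilon^{-2}+2)$ and suppose that $\log X\geq C$. Then
\[
\varepsilon^2\sum_{X\leq n\leq CX}\frac1n\geq\varepsilon^2(\log C-1)>C_f ,
\]
so \eqref{eq:main} forces $|\Delta_f(n)|\leq\varepsilon$ for some $n\in[X,CX]$. Thus the upper limit is at least $d-1$. It is at most $d-1$ by Proposition~\ref{prop:trim}.

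By partial summation, the sum in (iii) equals
\[
\sum_{2\leq n\leq X}\frac{\log L_f(n)}{n^2}+O(\log X)=\sum_{2\leq n\leq X}\bigl(d-1-\Delta_f(n)\bigr)\frac{\log n}{n}+O(\log X).
\]
By \eqref{eq:global} and the Cauchy--Schwarz inequality, the terms with $\Delta_f$ contribute $O((\log X)^2/\sqrt{\log\log X})$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $\mathcal A=\{X_1^{(n)},\ldots,X_k^{(n)}\}$ and $q=\kappa/n$. Note that $1\leq\kappa\leq n$ and $\kappa\asymp\min(k,n)$. Each event $\{m\in\mathcal A\}$ has probability $q$, and the indicators of two such events have covariance $(1-2/n)^k-(1-1/n)^{2k}\leq0$. Put $t(m)=\sum_{p>\kappa}\lambda_p(f(m))\log p$. Then
\begin{equation}\label{eq:sandwich}
-S_2\leq\log L_{f,n}(k)-\sum_{m\in\mathcal A}t(m)\leq S_1,
\end{equation}
where
\begin{align*}
S_1&=\sum_{p\leq\kappa}\max_{m\in\mathcal A}\lambda_p(f(m))\log p,\\
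S_2&=\sum_{\substack{m,m'\in\mathcal A\\ m<m'}}\sum_{p>\kappa}\min\{\lambda_p(f(m)),\lambda_p(f(m'))\}\log p .
\end{align*}

If $\kappa<2$, then $S_1=0$. Otherwise $q\log n\ll\log\kappa$, and \eqref{eq:count} gives
\[
\E S_1\leq\sum_{p\leq\kappa}\log p\sum_{j\geq1}\min\{1,qc_n(p^j)\}\ll\sum_{p\leq\kappa}(\log\kappa+q\log n)\ll\kappa .
\]
A given pair $m<m'$ lies in $\mathcal A$ with probability at most $q^2$. A prime $p>n$ divides a bounded number of the values $f(1),\ldots,f(n)$, so its contribution to the sum over all pairs is at most a constant times its term in \eqref{eq:T}. Using \eqref{eq:count} again, we obtain
\begin{align*}
\E S_2&\ll q^2\Bigl(\sum_{\kappa<p\leq n}\log p\sum_{j\geq1}c_n(p^j)^2+T_f(n)\Bigr)\\
&\ll q^2\Bigl(\frac{n^2}\kappa+n+T_f(n)\Bigr)\ll\kappa+q^2T_f(n).
\end{align*}

By \eqref{eq:roughmean}, the sum $\sum_{m\in\mathcal A}t(m)$ has mean $\kappa(d\log n-\log\kappa)+O(\kappa)$. To bound its fluctuations, let $H=\max_{m\leq n}\log|f(m)|=d\log n+O(1)$ and $u(m)=H-t(m)$. Then
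\[
\sum_{m\in\mathcal A}t(m)=H|\mathcal A|-\sum_{m\in\mathcal A}u(m).
\]
Here $0\leq u(m)\leq H$, and $\sum_{m\leq n}u(m)\ll n\log(2\kappa)$ by \eqref{eq:roughmean}. As the covariances are nonpositive,
\[
\Var\sum_{m\in\mathcal A}u(m)\leq q\sum_{m\leq n}u(m)^2\ll\kappa\log(2\kappa)\log n\ll\kappa^2\log n .
\]
We also have $\E\bigl||\mathcal A|-\kappa\bigr|\ll\kappa n^{-1/4}$. For $k>\sqrt n$ this follows from $\Var|\mathcal A|\leq\kappa$. For $k\leq\sqrt n$ it follows from $\E\bigl||\mathcal A|-\kappa\bigr|\leq2\,\E(k-|\mathcal A|)\leq k^2/n$.

Inserting these estimates into \eqref{eq:sandwich}, we find that
\[
\E\bigl|\log L_{f,n}(k)-\kappa(d\log n-\log\kappa)\bigr|\ll\kappa\sqrt{\log n}+q^2T_f(n).
\]
Divide by $\kappa(d\log n-\log\kappa)\geq\kappa\log n$ and use $T_f(n)=\Delta_f(n)\,n\log n+O(n)$. This gives the stated bound. The last two assertions follow from the definition of $\mathcal N_f$ and the boundedness of $\Delta_f$.
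\end{proof}

\appendix
\section{On large prime factors of consecutive polynomial values}

The following lemma was used in the proof of Lemma~\ref{lem:det}. For a fixed polynomial it is the classical argument of Chebyshev and Nagell \cite{Nag}. We need it uniformly in the coefficients.

\begin{lemma}\label{lem:rough}
Fix a number field $K$ and $c>0$, and let $2\leq R\leq D$ be integers. Let $P\in\Z[x]$ be primitive and irreducible of degree $\delta\geq2$, with a root in $K$ and with coefficients of modulus at most $D^c$. Let $I\subset[-D,D]$ be a set of $R$ consecutive integers, and put $\Pi=\prod_{t\in I}P(t)$. Then
\[
\sum_{p>D}\lambda_p(\Pi)\log p\geq\frac12R\log R-O(D),
\]
where the implied constant depends only on $K$ and $c$.
\end{lemma}

\begin{proof}
Note that $\delta\leq[K:\Q]$ and that $1\leq|P(t)|\leq D^{O(1)}$ for $t\in I$. If $y\geq1$ and $|P(t)|\leq y^\delta$, then $t$ is within distance $y$ of a root of $P$. There are at most $3\delta y$ such integers. So the $j$th smallest of the numbers $|P(t)|$, $t\in I$, is at least $(j/(3\delta))^\delta$, and
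\begin{equation}\label{eq:Pi}
\log|\Pi|\geq\delta R\log R-O(R)\geq2R\log R-O(R).
\end{equation}

Fix a prime $p$ and extend $\lambda_p$ to an algebraic closure of $\Q_p$. Since $P$ is primitive, Gauss's lemma gives
\[
\lambda_p(P(t))=\sum_\theta\lambda_p(t-\theta),\qquad t\in\Z,
\]
where $\theta$ runs over the $p$-adically integral roots of $P$. Only roots congruent to a rational integer can contribute. Let $\nu_p\leq\delta$ be their number. For such a root, choose $t_0\in I$ maximizing $\lambda_p(t_0-\theta)$. Then $\lambda_p(t-\theta)\leq\lambda_p(t-t_0)$ for the other $t\in I$, and the product of these differences $t-t_0$ divides $(R-1)!$. Also $\lambda_p(t_0-\theta)\leq\lambda_p(P(t_0))\ll\log D/\log p$. Hence
\begin{equation}\label{eq:local}
\lambda_p(\Pi)\log p\leq R\,\frac{\nu_p\log p}{p-1}+O(\log D).
\end{equation}

Let $Z$ be the product of the leading coefficient and the discriminant of $P$, so that $1\leq|Z|\leq D^{O(1)}$. Let $K_0\subset K$ be the field generated by a root of $P$. If $p\nmid Z$, then $\nu_p$ is the number of roots of $P$ modulo $p$. By Dedekind's theorem this is the number of prime ideals of norm $p$ in $K_0$. As $K$ has finitely many subfields, \eqref{eq:landau} gives
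\[
\sum_{p\leq D,\ p\nmid Z}\frac{\nu_p\log p}{p-1}\leq\log D+O(1).
\]
For the remaining primes, separating $p\leq\log D$ from $p>\log D$ gives
\[
\sum_{p\mid Z}\frac{\nu_p\log p}{p-1}\ll\log\log(3D)+\frac{\log|Z|}{\log D}\ll\log\log(3D).
\]
In particular, this last sum is at most $\frac12\log D+O(1)$. Summing \eqref{eq:local} over $p\leq D$ and using $R\log(D/R)\leq D$, we obtain
\[
\sum_{p\leq D}\lambda_p(\Pi)\log p\leq\frac32R\log D+O(D)\leq\frac32R\log R+O(D).
\]
Subtracting this from \eqref{eq:Pi} proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} G.~Alsmeyer, Z.~Kabluchko and A.~Marynych, \emph{Limit theorems for the least common multiple of a random set of integers}, Trans. Amer. Math. Soc. \textbf{372} (2019), 4585--4603.

\bibitem{Bar} B.~Barrios, \emph{An upper bound for the generalized greatest common divisor of rational points}, arXiv:2411.06050.

\bibitem{BKS} P.~Bateman, J.~Kalb and A.~Stenger, \emph{A limit involving least common multiples}, Amer. Math. Monthly \textbf{109} (2002), 393--394.

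\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{BMR} A.~Bostan, A.~Marynych and K.~Raschel, \emph{On the least common multiple of several random integers}, J. Number Theory \textbf{204} (2019), 113--133.

\bibitem{BIM} D.~Buraczewski, A.~Iksanov and A.~Marynych, \emph{A Brownian weak limit for the least common multiple of a random $m$-tuple of integers}, arXiv:2004.05643.

\bibitem{Cil} J.~Cilleruelo, \emph{The least common multiple of a quadratic sequence}, Compos. Math. \textbf{147} (2011), 1129--1150.

\bibitem{CRSZ} J.~Cilleruelo, J.~Ru\'e, P.~\v{S}arka and A.~Zumalac\'arregui, \emph{The least common multiple of random sets of positive integers}, J. Number Theory \textbf{144} (2014), 92--104.

\bibitem{Ent} A.~Entin, \emph{Lower bounds on the least common multiple of a polynomial sequence and its radical}, arXiv:2401.05184.

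\bibitem{EL} A.~Entin and S.~Landsberg, \emph{The least common multiple of polynomial values over function fields}, arXiv:2310.04164.

\bibitem{Fel} N.~I. Fel'dman, \emph{Improved estimate for a linear form of the logarithms of algebraic numbers}, Math. USSR-Sb. \textbf{6} (1968), 393--406.

\bibitem{HR} H.~Halberstam and K.~F. Roth, \emph{Sequences}, 2nd ed., Springer, 1983.

\bibitem{Hoo} C.~Hooley, \emph{On the power free values of polynomials}, Mathematika \textbf{14} (1967), 21--26.

\bibitem{KM} Z.~Kabluchko and A.~Marynych, \emph{Divisibility properties of polynomial expressions of random integers}, arXiv:2311.05369.

\bibitem{Lan} E.~Landau, \emph{Neuer Beweis des Primzahlsatzes und Beweis des Primidealsatzes}, Math. Ann. \textbf{56} (1903), 645--670.

\bibitem{Mat} Y.~Matsuzawa, \emph{Growth of generalized greatest common divisors along orbits of self-rational maps on projective varieties}, arXiv:2507.05027.

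\bibitem{MR} J.~Maynard and Z.~Rudnick, \emph{A lower bound on the least common multiple of polynomial sequences}, Riv. Mat. Univ. Parma \textbf{12} (2021), 143--150.

\bibitem{Nag} T.~Nagell, \emph{G\'en\'eralisation d'un th\'eor\`eme de Tchebycheff}, J. Math. Pures Appl. (8) \textbf{4} (1921), 343--356.

\bibitem{Roy} D.~Roy, \emph{A small value estimate for $\mathbb G_a\times\mathbb G_m$}, arXiv:1301.0663.

\bibitem{RZ} Z.~Rudnick and S.~Zehavi, \emph{On Cilleruelo's conjecture for the least common multiple of polynomial sequences}, Rev. Mat. Iberoam. \textbf{37} (2021), 1441--1458.

\bibitem{Sah} A.~Sah, \emph{An improved bound on the least common multiple of polynomial sequences}, J. Th\'eor. Nombres Bordeaux \textbf{32} (2020), 891--899.

\bibitem{Tec} M.~Technau, \emph{Zero sums amongst roots and Cilleruelo's conjecture on the LCM of polynomial sequences}, arXiv:2401.05724.

\bibitem{Vig} I.~Viglino, \emph{Least common multiples of polynomial values: averaging, ray classes, and Galois statistics}, arXiv:2610.39911.

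\end{thebibliography}

\end{document}
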